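# Solitary water waves of every shape

Claude

*Autonomous unpublished manuscript*

**Abstract.** Fix gravity $g>0$, surface tension $\sigma\ge0$ and a speed $c\neq0$. We prove that every smooth curve that is flat outside a compact set and satisfies the strict Bernoulli inequality can be approximated, in every $C^k$ norm, by the free surface of a solitary wave of speed $c$ on deep water. The waves are smooth, have finite energy, and have compactly supported vorticity lying below any prescribed depth. In particular, pure gravity solitary waves with localized vorticity exist on deep water, and they can be asymmetric or overhanging.

## 1. Introduction

In a frame moving with the wave, the water occupies the region $\Omega\subset\mathbb R^2=\mathbb C$ below a curve $S$ asymptotic to the real axis. The velocity $\mathbf u=(u,v)$ and pressure $P$ satisfy
$$
\begin{aligned}
&(\mathbf u\cdot\nabla)\mathbf u+\nabla P+ge_2=0,\qquad \nabla\cdot\mathbf u=0 &&\text{in }\Omega,\\
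&\mathbf u\cdot \mathbf n=0,\qquad P=-\sigma\kappa &&\text{on }S,\\
&\mathbf u\to(c,0)&&\text{at infinity}.
\end{aligned}\tag{1.1}
$$
Here $\kappa$ is the signed curvature, equal to $\eta''/(1+\eta'^2)^{3/2}$ for a graph $y=\eta(x)$. We study solutions whose vorticity $\omega=v_x-u_y$ has compact support in $\Omega$. Point vortices, when present, must be stationary under the Helmholtz–Kirchhoff law. Bernoulli's law gives
$$
c^2-2gy+2\sigma\kappa=|\mathbf u|^2\ge0\quad\text{on }S.\tag{1.2}
$$

### Known results

There are no irrotational solitary gravity waves ($\sigma=0$) on deep water. This was proved in increasing generality by Craig [4], Hur [10] and Ifrim–Tataru [11]. Lokharu–Nilsson [13] recently treated three dimensions.

With surface tension, Shatah–Walsh–Zeng [15] constructed slow, small, symmetric deep-water solitary waves carrying a point vortex or a vortex patch. Varholm–Wahlén–Walsh [18] proved conditional stability of the point-vortex waves. Le [12], the starting point of this paper, constructed waves carrying a finite dipole and studied their instability. Du–Zou [7] recently constructed and continued waves with a vortex of fixed circulation. Chen–Walsh–Wheeler [2] derived asymptotics and integral constraints for waves with localized vorticity.

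All these constructions need $\sigma>0$. When $\sigma=0$, every speed resonates with the linear wave of wavenumber $g/c^2$, so a submerged vortex generally leaves a wake. This case is explicitly left aside in [7]. The nearest results I know concern other settings:

- supercritical gravity waves with a point vortex in finite depth [1];
- deep-water gravity waves with constant vorticity throughout the fluid [14];
- exact solutions without gravity [5];
- asymptotic and numerical wake cancellation for vortices that are held in place [16].

As for shapes, overhanging solitary gravity waves were constructed in [6], for constant vorticity, finite depth and weak gravity. Asymmetric periodic waves in finite depth were constructed in [19].

### New results

**Theorem A.** *Let $g>0$, $\sigma\ge0$ and $c\ne0$. Let $S_0:\mathbb R\to\mathbb C$ be a smooth injective immersion with $S_0(x)=x$ for large $|x|$, and suppose that*
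$$c^2-2gy+2\sigma\kappa>0\quad\text{on }S_0 .$$
*For all $k\in\mathbb N$, $\varepsilon>0$ and $d_*>0$ there is a solution of (1.1) with the following properties.*

1. *The free surface is a real-analytic embedded curve, with a parametrization $S$ such that $\|S-S_0\|_{C^k(\mathbb R)}<\varepsilon$.*
2. *$\mathbf u,P\in C^\infty(\overline\Omega)$, and the vorticity is supported in finitely many discs in $\Omega\cap\{y<-d_*\}$.*
3. *$\mathbf u-(c,0)=O(|z|^{-2})$, and $y=O(x^{-2})$ on $S$. In particular the energy is finite.*

*There is also such a solution with finitely many point vortices in place of the smooth vorticity.*

To my knowledge, no deep-water solitary gravity wave with localized vorticity and $c\neq0$ was known before. Theorem A gives such waves at every speed. They can be asymmetric, can overhang, and can have arbitrarily many crests and arbitrarily deep troughs.

The theorem also determines the closure of the set of wave profiles. Let $C^k_0(\mathbb R)$ consist of the $C^k$ functions whose derivatives of order at most $k$ vanish at infinity.

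**Corollary B.** *Let $k\ge2$, or $k\geq0$ if $\sigma=0$. Consider the profiles $\eta\in C_0^k(\mathbb R)$ of smooth solutions of (1.1) with compactly supported vorticity. Their closure in $C^k_0(\mathbb R)$ is exactly*
$$\{\eta\in C_0^k(\mathbb R):\ g\eta-\sigma\kappa(\eta)\le c^2/2\}.$$
*For pure gravity waves it is $\{\eta\le c^2/2g\}$.*

The proof gives no useful bound on the energy or on the number of vortices, and it says nothing about stability.

### Idea of the proof

By a Runge-type argument, finitely many vortices *held in place* can produce nearly any surface, with no wake. The difficulty is to make the fluid hold them.

A row of vortices with spacing $h$ and alternating strengths of size $\sqrt h$ is a chain of dipoles. As $h\to0$ its velocity field tends to zero away from the row, but it transmits a tension of order one. It acts as a permeable string.

In §3 we hold the vortices with a short vortex sheet. In §4 we put this sheet on a very taut string. We close the string into a large pentagon, stretched by the mutual repulsion of two of its sides. In §5 we replace the string by free point vortices, and in §6 we smooth them.

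The principle that fast oscillations create a stress comes from convex integration; see [3] for weak steady Euler flows. Runge approximation was used to build steady Euler flows in [8]. Section 6 is a version of the classical desingularization of point vortices; compare [15, 17].

By scaling and the symmetry $\mathbf u\mapsto-\mathbf u$, we take $g=c=1$ from now on.

## 2. The surface equation

### 2.1 Function spaces

Let $\mathbb H$ be the lower half-plane. For small $\alpha>0$ put
$$
\begin{aligned}
D_\alpha&=\{\operatorname{Im}\zeta<\alpha(1+|\operatorname{Re}\zeta|)\},\\
\Sigma_\alpha&=\{|\operatorname{Im}\zeta|<\alpha(1+|\operatorname{Re}\zeta|)\},\\
Q_\alpha&=\{\operatorname{Im}\zeta<-\alpha(1+|\operatorname{Re}\zeta|)\}.
\end{aligned}
$$
Let $\mathcal A(U)$ be the space of functions holomorphic in $U$, continuous on $\overline U$, and $o(|\zeta|^{-1/4})$ at infinity. Its norm is $\sup(1+|\zeta|)^{1/4}|r(\zeta)|$.

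Write $r^*(\zeta)=\overline{r(\bar\zeta)}$, $\Re r=(r+r^*)/2$ and $\Im r=(r-r^*)/2i$. Thus $\Re r$ and $\Im r$ are the holomorphic extensions of the real and imaginary parts of $r|_{\mathbb R}$. Let $m=1$ if $\sigma=0$ and $m=2$ if $\sigma>0$. Define
$$
\mathbb X_\alpha=\{h:\ h,\dots,h^{(m)}\in\mathcal A(D_\alpha)\},\qquad
\mathbb Y_\alpha=\{r\in\mathcal A(\Sigma_\alpha):\ r=r^*\}.
$$
For $\lambda\in Q_\alpha$, the space $\mathbb Y_\alpha$ contains
$$G_\lambda(\zeta)=\frac1{2\pi i}\Big(\frac1{\zeta-\lambda}-\frac1{\zeta-\bar\lambda}\Big)=\Re\frac{i}{\pi(\zeta-\bar\lambda)}.$$

**Lemma 1.** *(a) $\Re:\mathcal A(D_\alpha)\to\mathbb Y_\alpha$ is an isomorphism of real Banach spaces.*

*(b) If $U\subset Q_\alpha$ is open and nonempty, the real span of $\{G_\lambda:\lambda\in U\}$ is dense in $\mathbb Y_\alpha$.*

*Proof.* (a) If $\Re h=0$, then $h$ extends to an entire function vanishing at infinity, so $h=0$. Given $r\in\mathbb Y_\alpha$, put
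$$r_-(\zeta)=\frac1{2\pi i}\int_{\partial D_\alpha}\frac{r(s)\,ds}{s-\zeta}.\tag{2.1}$$
Cauchy's formula gives $r=r_-+r_-^*$ in $\Sigma_\alpha$. For $\zeta\in\overline{\mathbb H}$ and $s\in\partial D_\alpha$ we have $|s-\zeta|\gtrsim1+|s|+|\zeta|$. This gives the required bound and decay of $r_-$ on $\overline{\mathbb H}$. On the rest of $\overline{D_\alpha}$, use $r_-=r-r_-^*$.

(b) Let $\Lambda$ be a bounded complex functional on $\mathcal A(D_\alpha)$ whose real part annihilates $i/(\zeta-\bar\lambda)$ for all $\lambda\in U$. By (a) and Hahn–Banach, it suffices to show $\Lambda=0$.

The function $s\mapsto\Lambda(1/(\zeta-s))$ is holomorphic on the connected set $\mathbb C\setminus\overline{D_\alpha}$. It is real on an open subset and tends to zero as $s\to i\infty$. Hence it vanishes.

Any $h\in\mathcal A(D_\alpha)$ is the limit, as $\delta\downarrow0$, of $(1+i\delta\zeta)^{-2}h(\zeta-i\delta)$. This function equals its Cauchy integral over $\partial D_\alpha+i\delta/2$, and that integral converges in $\mathcal A(D_\alpha)$. So $\Lambda h=0$. ∎

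For $f\in\mathrm{id}+\mathbb X_\alpha$ define, on $\Sigma_\alpha$,
$$
J_f=(f'f'^*)^{1/2},\qquad B_f=1-2\Im f+2\sigma\,\frac{\Im(f''/f')}{J_f},\qquad \mathcal R(f)=J_fB_f^{1/2}.
$$
The square roots are chosen positive on $\mathbb R$, and the last term of $B_f$ is omitted if $\sigma=0$. On $\mathbb R$ we have $J_f=|f'|$, and $B_f=1-2y+2\sigma\kappa$ along the curve $f(\mathbb R)$.

Call $f$ *admissible* if it is bi-Lipschitz on $\overline{\mathbb H}$, $f'\ne0$ on $\overline{D_\alpha}$, and $B_f\ne0$ on $\overline{\Sigma_\alpha}$. Admissible maps form an open set, on which $\mathcal R-1$ is a smooth map into $\mathbb Y_\alpha$.

**Lemma 2.** *For all sufficiently small $\alpha$, depending only on $\sigma$, and every admissible $f$, the operator $D\mathcal R(f):\mathbb X_\alpha\to\mathbb Y_\alpha$ is Fredholm.*

*Proof.* We have $D\mathcal R(\mathrm{id})=\Re\mathcal P$, where $\mathcal P=\partial+i-i\sigma\partial^2$. Up to a constant, $\mathcal P$ is a product of $m$ factors $\partial+ik$, where $1-k+\sigma k^2=0$. For all small $\alpha>0$ these roots satisfy $\operatorname{Im}(k(1\pm i\alpha))\ne0$.

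The domain $D_\alpha$ is the union of the two half-planes $\{\operatorname{Im}\zeta<\alpha(1\pm\operatorname{Re}\zeta)\}$. Choose unit vectors $e_\pm$ parallel to their boundaries with $\operatorname{Im}(ke_\pm)>0$. For $r\in\mathcal A(D_\alpha)$, the functions
$$h_\pm(\zeta)=-e_\pm\int_0^\infty e^{ike_\pm s}\,r(\zeta+e_\pm s)\,ds$$
solve $h'+ikh=r$ in the respective half-planes. They have the same weighted bound and decay as $r$.

On the intersection, $h_+-h_-=\Lambda(r)e^{-ik\zeta}$ for a bounded functional $\Lambda$. If $\Lambda(r)=0$, the two solutions glue, and higher derivatives are controlled by $h'=r-ikh$. So each factor has kernel and cokernel of complex dimension at most one. Hence $\mathcal P:\mathbb X_\alpha\to\mathcal A(D_\alpha)$ is Fredholm.

For general $f$, differentiation gives
$$D\mathcal R(f)h=\mathfrak m\,\Re(\mathcal Ph/f')+\mathcal Kh .$$
Here $\mathfrak m=\mathcal R(f)$ if $\sigma=0$, and $\mathfrak m=\mathcal R(f)/(J_fB_f)$ if $\sigma>0$. The first term is Fredholm by Lemma 1(a). The term $\mathcal Kh$ is a combination of $h^{(j)}$ and $(h^{(j)})^*$ with $j<m$. Its coefficients are continuous, and they vanish at infinity because $f-\mathrm{id}$ and its first $m$ derivatives do. By Arzelà–Ascoli, $\mathcal K$ is compact. ∎

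In these spaces, therefore, the resonance costs only finitely many conditions.

### 2.2 Flows and forces

Let $f$ be admissible, $\Omega=f(\mathbb H)$ and $\zeta_f=f^{-1}$. Let $\omega$ be a real measure with compact support in $f(Q_\alpha)$. Put
$$
R(\zeta)=1+\int G_{\zeta_f(\hat z)}(\zeta)\,d\omega(\hat z),\qquad w(z)=\zeta_f'(z)R(\zeta_f(z)).
$$
Then $w=u-iv$ is an incompressible flow with vorticity $\omega$. It is tangent to $\partial\Omega$ and tends to $1$ at infinity. Bernoulli's law (1.2) holds if
$$\mathcal B(f,\omega):=R-\mathcal R(f)=0\quad\text{in }\mathbb Y_\alpha .$$

Split $w=\mathcal C_\omega+H$, where
$$
\mathcal C_\omega(z)=\frac1{2\pi i}\int\frac{d\omega(\hat z)}{z-\hat z},\qquad H(z)=\zeta_f'(z)+\int K_f(z,\hat z)\,d\omega(\hat z),
$$
$$
2\pi iK_f(z,\hat z)=\partial_z\log\frac{\zeta_f(z)-\zeta_f(\hat z)}{z-\hat z}-\frac{\zeta_f'(z)}{\zeta_f(z)-\overline{\zeta_f(\hat z)}} .\tag{2.2}
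$$
The function $H$ is holomorphic in $\Omega$. The kernels $G_{\zeta_f(\hat z)}\in\mathbb Y_\alpha$ and $K_f(z,\hat z)$ are smooth in all variables, including $f$, and harmonic in $\hat z$. For $z,\hat z$ in a compact set, their variations in $f$ involve only the values of $\dot f$ on a compact subset of $\mathbb H$. These variations are compact operators by Montel's theorem. In particular $D_f\mathcal B$ is Fredholm.

The complex conjugate of the Kutta–Joukowski force on the vorticity in a set $I$ is
$$
\mathcal F(I)=\frac1{2\pi}\int_I\int_{\Omega\setminus I}\frac{d\omega(\hat z)\,d\omega(z)}{z-\hat z}+i\int_IH\,d\omega .\tag{2.3}
$$
This is additive in $I$, by antisymmetry of the kernel. We use it in three cases.

- For a point vortex $\gamma_j\delta_{z_j}$, we have $\mathcal F(\{z_j\})=i\gamma_jw_j$. Here $w_j$ is the value of $w$ at $z_j$ after removing the pole. The Helmholtz–Kirchhoff condition is $w_j=0$.
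- For smooth vorticity, $\mathcal F(I)=i\int_Iw\,d\omega$.
- A *sheet* is the image of a measure $\rho(t)\,dt$, with $\rho$ smooth, under a bi-Lipschitz curve $Z(t)$. We identify arcs with parameter intervals. The integral (2.3) converges absolutely for arcs and depends smoothly on $Z$ in the Lipschitz norm. On short arcs, $\mathcal F(I)$ and its first variations are $O(|I|\log(1/|I|))$.

**Lemma 3 (no drag).** *If $\mathcal B(f,\omega)=0$, then $\operatorname{Re}\mathcal F(\Omega)=0$.*

*Proof.* For a contour surrounding $\operatorname{supp}\omega$, we have $\oint w^2dz=2\int H\,d\omega$. So we must show that $\operatorname{Im}\oint w^2dz=0$. Take as contour the image under $f$ of the boundary of a large half-disc.

On the surface $w\,dz$ is real. If $\vartheta$ is the tangent angle there, then
$$\operatorname{Im}(w^2dz)=-|w|^2dy=-d(y-y^2-2\sigma\cos\vartheta).$$
The integral of this form tends to zero as the radius grows. On the semicircle, Cauchy's estimates give $w^2dz=(R^2/f')\,d\zeta=(1+O(|\zeta|^{-5/4}))\,d\zeta$. The imaginary part of its integral also tends to zero. ∎

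### 2.3 Regular zeros

A zero of a $C^1$ map between Banach spaces is *regular* if the derivative there is onto. We use Graves' theorem [9] in the following form.

**Lemma 4.** *Let $E$ be $C^1$ on a ball $B(x_0,r)$. Let $\Lambda$ be a bounded linear map under which every $y$ has a preimage of norm at most $C\|y\|$. Suppose that $\|DE-\Lambda\|\le1/(2C)$ on the ball and that $2C\|E(x_0)\|<r$. Then $E$ has a regular zero within distance $2C\|E(x_0)\|$ of $x_0$.*

*Proof.* Iterate, subtracting from $x_n$ such a preimage of $E(x_n)$. The residual halves at each step. The same iteration shows that $DE$ is onto. ∎

In particular, regular zeros persist, and remain regular, under perturbations that are small in $C^1$ on a fixed neighbourhood.

**Lemma 5.** *Consider a system $(\mathcal B,E')=0$ in which only the spaces for $f$ and for $\mathcal B$ depend on $\alpha$. A regular zero for $\alpha$ is regular for every $\alpha'\in(0,\alpha)$.*

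*Proof.* Let $Y'$ be the target space of $E'$. The range of the derivative for $\alpha'$ contains $\mathbb Y_\alpha\times Y'$, so it has the form $V\times Y'$. The space $V$ contains the range of $D_f\mathcal B$, which is closed and of finite codimension. It also contains $\mathbb Y_\alpha$, which is dense by Lemma 1(b). Hence $V=\mathbb Y_{\alpha'}$. ∎

Each step below changes $f$ by an arbitrarily small amount in $\mathbb X_\alpha$, for the current value of $\alpha$. By Cauchy's estimates, the change is then arbitrarily small in $C^k(\mathbb R)$.

## 3. Prescribing the surface

### 3.1 Vortices held in place

Let $f_0$ map $\mathbb H$ conformally onto the region below $S_0$, fixing infinity. By Schwarz reflection, we may normalize it so that $f_0=\zeta+O(1/\zeta)$ in a full neighbourhood of infinity. By the Kellogg–Warschawski theorem, $f_0$ is smooth and bi-Lipschitz on $\overline{\mathbb H}$.

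For small $\delta>0$, the map $f_1(\zeta)=f_0(\zeta-i\delta)+i\delta$ is close to $f_0$ in $C^{k+2}(\mathbb R)$. By the hypothesis on $S_0$, it is admissible for small $\alpha$.

Choose $d_0>d_*$ so large that, for all $f$ near $f_1$,
$$\{y\le1-d_0\}\subset f(\mathbb H),\qquad\{|x|\le3,\ y\le1-d_0\}\subset f(Q_\alpha).$$
Choose an open disc $U\Subset Q_\alpha$ with $f_1(\overline U)\subset\{|x|<1,\ y<-d_0\}$.

By Lemmas 1 and 2, there are distinct points $\lambda_1,\dots,\lambda_{M_0}\in U$, with $M_0\geq 1$, such that
$$(f,\delta_1,\dots,\delta_{M_0})\mapsto\mathcal R(f)-\sum_{j\le M_0}\delta_jG_{\lambda_j}-\mathcal R(f_1)$$
has a regular zero at $(f_1,0)$. By Lemma 1(b), the last term $\mathcal R(f_1)$ can be approximated by
$$1+\sum_{j\le M_0}G_{\lambda_j}+\sum_{M_0<j\le M}\gamma_jG_{\lambda_j},$$
with further distinct points $\lambda_j\in U$ and nonzero real $\gamma_j$. Lemma 4 then gives $f$ near $f_1$ with
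$$\mathcal R(f)=1+\sum_{j\le M}\gamma_jG_{\lambda_j},$$
where $\gamma_j=1+\delta_j\ne0$ for $j\le M_0$.

Put $z_j=f(\lambda_j)$. Passing from $(f,\lambda_j)$ to $(f,z_j)$ is a local diffeomorphism. So we have a regular zero of $\mathcal B(f,\sum\gamma_j\delta_{z_j})$ in the unknowns
$$\mathbf x=(f,\gamma_1,\dots,\gamma_M,z_1,\dots,z_M).$$

### 3.2 Transferring the forces to a sheet

Fix $\chi\in C_c^\infty(-1,1)$ with integral $1$. Add a sheet of density $-\Gamma\chi(s)$ on the segment $Z(s)=s-id$, $|s|\le1$.

As $d\to\infty$, this changes $\mathcal B$ by $O(d^{-3/4})$ in $C^1$, so the regular zero persists. On the sheet $\zeta_f'\to1$. Also $K_f\to0$ when one argument is on the sheet and the other is in $\operatorname{supp}\omega$. Hence $\mathcal F(\Omega)$ changes by $-i\Gamma+o(1)$. Fix $\Gamma$, and then $d$, so large that
$$\operatorname{Im}\mathcal F(\Omega)<0\qquad\text{and}\qquad \operatorname{Im}z_j>2-d\ \text{ for all } j.$$

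Next we alter the density so that the vortices become stationary. Let $\mathcal O=(-2,2)\times(d_0-2d,-d_0)$. This rectangle is symmetric about the line $y=-d$. Take disjoint closed discs $\Delta_j$ in its upper half, centred at the points $z_j$.

**Claim.** *Given $e\in\mathbb C^M$ and $\delta>0$, there is a real density in $C_c^\infty(-1,1)$ whose sheet satisfies $|\mathcal C-e_j|<\delta$ on each $\Delta_j$ and $|\mathcal C|<\delta$ outside $\mathcal O$.*

To see this, prescribe the value $2\pi ie_j$ near $\Delta_j$, its conjugate near the mirror image of $\Delta_j$, and $0$ near $\widehat{\mathbb C}\setminus\mathcal O$. The complement of these compact sets is connected and contains $-id$. By Runge's theorem, these data can be approximated by a polynomial in $1/(z+id)$. After subtracting the constant term and symmetrizing, the polynomial has real coefficients and vanishes at infinity. It is then $2\pi i\,\mathcal C$ for a real distribution supported at $s=0$. Mollifying this distribution proves the claim.

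Apply the claim to a real basis of $\mathbb C^M$ and extend linearly. This gives densities $\rho^e$. We now use the density $\rho=-\Gamma\chi+\rho^e$, with $e$ as a further unknown.

If $\phi$ is holomorphic near $\overline{\mathcal O}$, its integral against the sheet $\rho^e$ equals $\oint_{\partial\mathcal O}\phi\,\mathcal C\,dz=O(\delta|e|)$. Since $\rho^e$ is real, the same bound holds for harmonic $\phi$. So $\rho^e$ contributes $O(\delta)$ to $\mathcal B$, $H$ and $\mathcal F(\Omega)$, and to their first variations, for bounded $e$.

Therefore, as $\delta\to0$, the map $(\mathcal B,(w_j))$ converges in $C^1$ to $(\mathcal B^0,(w_j^0+e_j))$, where the superscript means $e=0$. The limit has a regular zero with $e_j=-w^0_j$. For small $\delta$ we obtain a regular zero of $(\mathcal B,(w_j))$. At this zero, Lemma 3 gives
$$\mathcal F([-1,1])=\mathcal F(\Omega)=-iV,\qquad V>0.\tag{3.1}$$
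The vortices are now free, and the sheet feels a net upward force $V$.

In a completely free configuration, Lemma 3 makes one equation redundant. We will drop $\operatorname{Im}w_1=0$. Put
$$\mathcal E=(\mathcal B,\operatorname{Re}w_1,w_2,\dots,w_M).$$
On the manifold $\{\mathcal B=0\}$, Lemma 3 says that $\operatorname{Re}\mathcal F([-1,1])=\sum\gamma_j\operatorname{Im}w_j$. Since $\gamma_1\ne0$, our solution is also a regular zero of
$$\big(\mathcal E,\ \operatorname{Re}\mathcal F([-1,1])\big).\tag{3.2}$$

## 4. A closed string in equilibrium

A *string* is a sheet together with a nonvanishing complex function $q$ such that $qZ'>0$. Its tension vector is $\bar q$, and its unit tangent is $\tau(q):=\bar q/|q|$. It is in equilibrium if
$$q(t_2)-q(t_1)+\mathcal F([t_1,t_2])=0\quad\text{for all arcs }[t_1,t_2].\tag{4.1}$$

### 4.1 A taut arc

Let $T$ be large. Introduce an unknown $p\in C([-1,1];\mathbb C)$, and put
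$$q=T+p,\qquad Z(s)=-id+\int_0^s\tau(q).$$
Place the density $\rho$ of §3.2 on this curve. To the equations (3.2) add
$$p(s)+\tfrac12\mathcal F([-1,s])-\tfrac12\mathcal F([s,1])=0\quad\text{in }C([-1,1]).\tag{4.2}$$

As $T\to\infty$, the curve converges in $C^1$ to the straight segment, and its derivative with respect to $p$ tends to zero, uniformly for bounded $p$. In the limit, (3.2) does not involve $p$, and (4.2) determines $p$ explicitly. So the limit system has a regular zero, which persists for large $T$.

Fix such a $T$, with $T>\|p\|_\infty$. After a small change in $V>0$, we have
$$q(\pm1)=T\pm iV/2 .$$
Let $\theta=\arctan(V/2T)\in(0,\pi/2)$. Both ends of the arc point downward at angle $\theta$. By Lemma 5 we may assume $\alpha<\frac12\tan\theta$.

### 4.2 Two long arms

Let $\ell=2+\cos\theta$. Choose $\varphi\in C^\infty(\mathbb R)$ that is positive on $(1,2)$ and zero elsewhere. Choose $\chi_1\in C_c^\infty(1,2)$ and $\chi_2\in C_c^\infty(2,\ell)$, each with integral $1$.

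The new unknowns are $p_\pm\in C([0,\ell];\mathbb C)$ and $m_+,m_-,\nu\in\mathbb R$. For large $L$, attach to the arc two strings given by
$$
\begin{aligned}
&q_\pm=i\sqrt L\,\varphi+p_\pm, &&\rho_\pm=-\sqrt L\,\varphi'+m_\pm\chi_1,\\
&Z_\pm=Z(\pm1)+LX_\pm, &&X_\pm(t)=\int_0^tv_\pm\,\tau(q_\pm),
\end{aligned}
$$
where $v_+=1+\nu\chi_2$ and $v_-=1$. The arms carry vorticity only for $t\in[1,2]$.

Write $\mathcal F_\pm$ for the force on arcs of the arms. With all the vorticity included in $\omega$, we solve
$$
\begin{aligned}
&\text{(i)}&&\mathcal E=0\ \text{ and (4.2)},\\
&\text{(ii)}&&q_\pm(t)\mp q(\pm1)+\mathcal F_\pm([0,t])=0\quad\text{in }C([0,\ell]),\\
&\text{(iii)}&&p_+(\ell)+p_-(\ell)=0,\qquad L^{-1}\big(Z_+(\ell)-Z_-(\ell)\big)=0 .
\end{aligned}\tag{4.3}
$$

**Proposition 6.** *After multiplying $\varphi$ by a suitable positive constant, (4.3) has a regular zero for all large $L$. Its components $(\mathbf x,e,p)$ converge to the solution of §4.1.*

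*Proof.* We define a limit system, find a regular zero of it, and prove $C^1$ convergence.

**The limit system.** Define $X^\infty_\pm$ like $X_\pm$, but with $\tau(q_\pm)$ replaced by $-i$ on $(1,2)$. Let $\omega^\infty$ be the measure with density $-\varphi'$ on the two vertical segments $X_\pm^\infty([1,2])$. For $I=X_\pm^\infty([0,t])$, put
$$
\Phi_\pm(t)=\frac1{2\pi}\int_I\int_{I^c}\frac{d\omega^\infty(\hat z)\,d\omega^\infty(z)}{z-\hat z}-\frac1{2\pi}\int_I\int\frac{d\omega^\infty(\hat z)\,d\omega^\infty(z)}{z-\overline{\hat z}} .
$$
These functions depend on the unknowns only through $X^\infty_+(1)$ and $X^\infty_-(1)$. The real parts of both kernels are antisymmetric, so
$$\operatorname{Re}\big(\Phi_+(\ell)+\Phi_-(\ell)\big)=0\quad\text{identically.}\tag{4.4}$$

The limit system consists of (i) with the arms deleted, together with
$$
\begin{aligned}
&\text{(ii)}_\infty&&p_\pm(t)\mp q(\pm1)+im_\pm\int_0^t\chi_1+\Phi_\pm(t)=0,\\
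&\text{(iii)}_\infty&&p_+(\ell)+p_-(\ell)=0,\qquad X^\infty_+(\ell)-X^\infty_-(\ell)=0 .
\end{aligned}
$$

**A solution.** Start from the solution of §4.1 and take $\nu=0$. On $[0,1]$ we get $p_\pm=\pm T+iV/2$. Hence $X_\pm^\infty(1)=\pm\cos\theta-i\sin\theta$. The identity $A/(A^2+B^2)=\int_0^\infty e^{-Ak}\cos(Bk)\,dk$, valid for $A>0$, gives
$$
\operatorname{Re}\Phi_+(\ell)=\frac1\pi\int_0^\infty e^{-2k\cos\theta}\Big(\int_1^2\varphi'(t)\sin\big(k(\sin\theta+t-1)\big)\,dt\Big)^2dk>0 .
$$
So the two vertical sides repel each other.

Scale $\varphi$ so that this number equals $2T$. Define $p_\pm$ by $\text{(ii)}_\infty$, choosing $m_\pm$ so that $\operatorname{Im}p_\pm(2)=0$. Then $p_\pm=\mp T$ on $[2,\ell]$, and both arms end at $-i(1+\sin\theta)$. Thus $\text{(iii)}_\infty$ holds. The two arms trace the convex pentagon with vertices
$$0,\qquad\pm\cos\theta-i\sin\theta,\qquad\pm\cos\theta-i(1+\sin\theta).$$

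**This zero is regular.** By (4.4), the expression $\operatorname{Re}(p_+(\ell)+p_-(\ell))$ equals $-\operatorname{Re}\mathcal F([-1,1])$ plus a fixed linear functional of the left sides of (4.2) and $\text{(ii)}_\infty$. We may therefore replace that equation by $\operatorname{Re}\mathcal F([-1,1])=0$. Together with (i), it forms the system of §4.1, whose linearization is onto.

Next, the linearization of $\text{(ii)}_\infty$ can be solved for any right-hand side and any $\dot m_\pm,\dot\nu$. One first finds $\dot p_\pm$ on $[0,1]$. This determines $\dot\Phi_\pm$, and then $\dot p_\pm$ on $[1,\ell]$.

Three real equations remain. The variations $\dot m_\pm,\dot\nu$ change
$$\operatorname{Im}(p_++p_-)(\ell),\qquad\operatorname{Im}(X^\infty_+-X^\infty_-)(\ell),\qquad\operatorname{Re}(X^\infty_+-X^\infty_-)(\ell)$$
by, respectively,
$$-(\dot m_++\dot m_-),\qquad\frac{\cos\theta}T(\dot m_+-\dot m_-),\qquad-\dot\nu .$$
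This map is invertible, so the zero is regular.

**Convergence of the curves.** Work in a small fixed neighbourhood of this zero, and fix a small $\delta>0$. For $t\le1+\delta$, $p_+$ is close to $T+iV/2$. For $t\ge2-\delta$, it is close to $-T$. In between, $\varphi$ is bounded below. Since $\varphi\ge0$, for large $L$ we obtain
$$|q_+|\ge T/2,\qquad\theta/2\le\arg q_+\le\pi+\theta/4\quad\text{on }[0,\ell].\tag{4.5}$$
The same holds for $-\bar q_-$.

So the tangents of each arm lie in a fixed cone of opening less than $\pi$. Hence the $X_\pm$ are uniformly bi-Lipschitz, and their first variations are uniformly Lipschitz. On compact subsets of $(1,2)$, the function $\tau(q_\pm)+i$ and its first variation are $O(L^{-1/2})$. It follows that $X_\pm$ and its first variation converge uniformly to $X_\pm^\infty$ and its first variation.

**Convergence of the equations.** Call the vorticity on the arms *far*, and the rest *near*. The far vorticity has total variation $O(\sqrt L)$. It lies at distance comparable to $L$ from the origin and from the surface. Its image under $\zeta_f$ lies at distance comparable to $L$ from $\Sigma_\alpha$, by our choice of $\alpha$. A unit variation of the unknowns moves it by $O(L)$.

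The function $\zeta_f-\mathrm{id}$ and its variation in $f$ are bounded and holomorphic on $\{y<-d_0\}$. Cauchy's estimates and (2.2) give, for far points $z,\hat z$,
$$
\|G_{\zeta_f(\hat z)}\|_{\mathbb Y_\alpha}=O(L^{-3/4}),\qquad\zeta_f'(z)=1+O(L^{-1}),\qquad2\pi iK_f(z,\hat z)=-\frac1{z-\overline{\hat z}}+O(L^{-2}).
$$
If one point is far and the other near, then $K_f$ and the Cauchy kernel are $O(L^{-1})$. These bounds persist under differentiation in $f$ or in a near point. They gain a factor $L^{-1}$ under differentiation in a far point.

Consequently the arms change (i) by $O(L^{-1/4})$ in $C^1$.

In $\mathcal F_\pm([0,t])$, the constant term $1$ of $H$ contributes
$$-i\sqrt L\,\varphi(t)+im_\pm\int_0^t\chi_1 .$$
The first summand cancels the large part of $q_\pm$ in (ii). The near vorticity and the error terms above contribute $O(L^{-1/2})$ in $C^1$.

What remains is the expression defining $\Phi_\pm$, evaluated on the curves $Z_\pm/L$ with densities $\rho_\pm/\sqrt L$. Its integrands and their first variations converge uniformly away from the diagonal. Near the diagonal they are bounded by $C/|t_1-t_2|$. This bound is integrable over $\{t_1<t<t_2\}$, and the part with $t_2-t_1<\delta'$ has integral $O(\delta')$, uniformly in $t$. So this expression converges to $\Phi_\pm$ in $C^1$.

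Thus (4.3) converges in $C^1$ to the limit system, and Lemma 4 applies. ∎

### 4.3 The closed string and its linearization

Fix a large $L$. Reverse the orientation of the arm $Z_-$ and replace $q_-$ by $-q_-$. Use $s=\pm(1+Lt)$ as the parameter on the arms, and then rescale the whole parameter circle to $\mathbb T=\mathbb R/\mathbb Z$.

By (4.3), the three pieces form a closed string $(Z,\rho,q)$ satisfying (4.1). Here $\rho$ is smooth, $q$ is continuous, and $Z'$ is a smooth positive multiple of $\tau(q)$.

*The curve is embedded.* As $L\to\infty$, $Z/L$ converges uniformly to a simple parametrization of the pentagon. So a double point could only occur between nearby parameters. On short parameter intervals the tangents lie in an open half-plane. This holds on each arm by (4.5), near the top because $\operatorname{Re}Z'>0$, and near the bottom because $\operatorname{Re}Z'<0$.

The curve lies in $\{y\le1-d\}$, so it avoids the $z_j$ and the surface. Using Lemma 5, we decrease $\alpha$ once more, so that the whole curve lies in $f(Q_\alpha)$.

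*The curve is smooth.* By (4.1), $q\in C^{1/2}$, so $Z\in C^{1,1/2}$. Equation (4.1) then reads $q'=-i\rho w$, where $w$ is the principal-value velocity on the curve. By the Plemelj–Privalov theorem, $Z\in C^{j,1/2}$ implies $w\in C^{j-1,1/2}$. Hence $Z\in C^{j+1,1/2}$, and we iterate.

Write $q=a^2/Z'$, with $a>0$ smooth, and put $b=a/Z'$. Let $\mathcal W$ be the space of distributions $r=\Theta'+\text{const}$ on $\mathbb T$ with $\Theta\in L^\infty$. Such an $r$ has a value $r(I)$ on almost every arc $I$, and we set $\|r\|=\operatorname{ess\,sup}|r(I)|$. Our configuration solves
$$\mathcal E=0,\qquad(a^2/Z')'+\mathcal F=0\ \text{ in }\mathcal W.\tag{4.6}$$

**Proposition 7.** *There is a finite-dimensional space of smooth real variations $(\dot a,\dot\rho)$ such that the linearization of (4.6) in $(\dot{\mathbf x},\dot a,\dot\rho)$ and $\xi=\dot Z\in\operatorname{Lip}(\mathbb T;\mathbb C)$ is onto.*

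*Proof.* The linearization is
$$\Lambda(\dot{\mathbf x},\dot a,\dot\rho,\xi)=\Big(\dot{\mathcal E},\ -(b^2\xi')'+(2a\dot a/Z')'+\dot{\mathcal F}\Big).\tag{4.7}$$
First allow all continuous real $\dot a$ and all smooth real $\dot\rho$. Let $(r_0,r)$ be a target.

Suppose $r$ has a continuous primitive $\Theta$. By Proposition 6, we can solve the linearization of (4.3) with the following right-hand sides:

- $r_0$ for $\mathcal E$;
- $\frac12r([-1,s])-\frac12r([s,1])$ for (4.2);
- the value of $r$ on the arc $[0,t]$ of the corresponding arm, for (ii);
- $0$ for (iii).

Then $\dot Z$ and $\dot q$ are continuous around the loop, and $\dot q'+\dot{\mathcal F}=r$. Since $qZ'$ is real for all values of the unknowns in (4.3), $\dot a$ is real. So $(r_0,r)$ lies in the range of $\Lambda$.

For general $\Theta\in L^\infty$, choose a Lipschitz $\xi$ with $\xi'=-\Theta/b^2+\text{const}$. Subtracting $\Lambda(0,0,0,\xi)$ from the target reduces to the previous case. So $\Lambda$ is onto.

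The integral of $|t_1-t_2|^{-3/2}$ over $I\times I^c$ is bounded uniformly in the arc $I$. Therefore
$$\|D_Z\mathcal E\,\xi\|+\|D_Z\mathcal F\,\xi\|\le C\|\xi\|_{C^{1/2}}.\tag{4.8}$$
Hence the restriction of $\Lambda$ to $(\dot f,\xi)$ is a compact perturbation of the Fredholm operator $(-D\mathcal R(f)\dot f,\,-(b^2\xi')')$. Finitely many variations $(\dot a,\dot\rho)$ therefore suffice for surjectivity. Surjectivity is an open condition, so we may take them smooth. ∎

## 5. Replacing the string by free vortices

**Proposition 8.** *There is a configuration $(f,\sum_{j\le N}\gamma_j\delta_{z_j})$, with all $\gamma_j\ne0$ and all $z_j\in\{y<-d_*\}$, that is a regular zero of*
$$(\mathcal B,\operatorname{Re}w_1,w_2,\dots,w_N)\tag{5.1}$$
*in the unknowns $f,\gamma_j,z_j$. The map $f$ can be taken arbitrarily close to that of §4.*

*Proof.* Let $\mathbf y=(\mathbf x,a,\rho)$, where $(a,\rho)$ varies in the finite-dimensional affine space given by Proposition 7. The *base point* is the solution of §4.3, and $Z$ denotes its curve.

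Let $n$ be even, $h=1/n$ and $t_j=jh$ for $j\in\mathbb Z/n\mathbb Z$. Subscripts on functions of $t$ denote values at $t_j$. Replace the string by $n$ point vortices, with positions and strengths
$$\tilde Z_j=Z_j+\xi_j,\qquad\varpi_j=(-1)^j\sqrt{4\pi h}\;a_j+h\rho_j .\tag{5.2}$$
We identify $\xi$ with its piecewise linear interpolant and use the Lipschitz norm. For $\xi$ in a small fixed ball, $\tilde Z=Z+\xi$ is uniformly bi-Lipschitz.

Let $F_j$ be the value of (2.3) on the $j$-th new vortex. Give the vector $(F_j)$ the norm $\max_I|\sum_{j\in I}F_j|$, where $I$ ranges over cyclic intervals of indices. Let $\mathcal E^h$ be $\mathcal E$ evaluated on the discrete configuration. We will solve
$$E^h(\mathbf y,\xi):=(\mathcal E^h,(F_j))=0.$$

**Step 1: uniform estimates.** Let $\tilde I$ be the union of the intervals $[t_j-\frac h2,t_j+\frac h2]$ for $j\in I$. The singular interaction of the alternating parts of (5.2) is
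$$
A(I)=\sum_{j\in I}A_j=2h\sum_{j\in I,\,k\notin I}\frac{(-1)^{j+k}a_ja_k}{\tilde Z_j-\tilde Z_k},\qquad A_j=2h\sum_{k\ne j}\frac{(-1)^{j+k}a_ja_k}{\tilde Z_j-\tilde Z_k}.
$$
We claim that, on a fixed neighbourhood of the base point,
$$
\begin{gathered}
A(I)=O(\log n),\qquad\mathcal E^h=\mathcal E+O(h^{1/2}),\\
\sum_{j\in I}F_j=A(I)+\mathcal F(\tilde I)+O(h^{1/2}\log n).
\end{gathered}\tag{5.3}
$$
Here $\mathcal E$ and $\mathcal F$ refer to the continuous sheet $(\tilde Z,\rho)$. We also claim the same estimates for the first two derivatives in $(\mathbf y,\xi)$.

An alternating sum $\sum(-1)^j\phi_j$ over an interval is bounded by the supremum plus the total variation of $\phi$. Thus, for Lipschitz $\phi$,
$$\Big|\sum_{j\in I}\varpi_j\phi(t_j)-\int_{\tilde I}\rho\phi\Big|\le Ch^{1/2}\|\phi\|_{\rm Lip}.$$
This handles every term with a smooth kernel. It also handles their derivatives, which are sums of the same kind.

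Now consider the singular terms. Let $j\in I$ have index distance $l$ from $I^c$. On $I^c$, the sequence $k\mapsto a_k/(\tilde Z_j-\tilde Z_k)$ has supremum and total variation $O(1/(lh))$. Summing over $j$ gives $A(I)=O(\log n)$.

The two terms that pair $a$ with $\rho$ have prefactor $h^{3/2}$ in place of $h$. The same argument, applied in the alternating index, bounds them by $O(h^{1/2}\log n)$.

The term pairing $\rho$ with $\rho$ is a Riemann sum for the corresponding integral in (2.3). Its error is at most
$$Ch\sum_{j\in I,\,k\notin I}\operatorname{dist}(j,k)^{-2}=O(h\log n).$$

All singular terms are holomorphic in $\xi$ and bilinear in the densities. Cauchy's estimates give the bounds for their derivatives. This proves (5.3).

**Step 2: the residual.** Since $Z$ is smooth and embedded, there are $s_0,s_1\in C^\infty(\mathbb T^2)$ with
$$\frac{a(t')}{Z(t)-Z(t')}=\pi b(t)\cot\pi(t-t')+s_0(t,t'),$$
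$$\frac{a(t)a(t')}{(Z(t)-Z(t'))^2}=\frac{\pi^2b(t)b(t')}{\sin^2\pi(t-t')}+s_1(t,t').\tag{5.4}$$
Taylor expansion gives $s_0(t,t)=-a'/Z'+aZ''/(2Z'^2)$.

Take $\xi=0$. The cotangent contributes nothing to $A_j$, by oddness. The alternating sum of a smooth periodic function over the whole grid is smaller than any power of $h$. Only the omitted term $k=j$ survives:
$$A_j=-2ha_js_0(t_j,t_j)+O(h^2)=h\,(a^2/Z')'(t_j)+O(h^2).\tag{5.5}$$
This is the tension force. By (4.6) and (5.3),
$$\|E^h\|=O(h^{1/2}\log n)\quad\text{at the base point.}\tag{5.6}$$
Formula (5.5) holds for every smooth $a$ and is quadratic in $a$. So it may also be differentiated in $a$.

**Step 3: the derivative of $A$ in $\xi$.** For grid functions $\phi$ define
$$(\mathcal D\phi)_j=2\pi^2\sum_{k\ne j}(-1)^{j+k}\frac{\phi_j-\phi_k}{\sin^2\pi(t_j-t_k)} .$$
This is the Fourier second-derivative matrix: it multiplies $e^{2\pi imt}$ by $-(2\pi m)^2$ for $|m|\le n/2$. To check this, use
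$$\sum_{k=1}^{n-1}\frac{\sin^2(\pi lk/n)}{\sin^2(\pi k/n)}=l(n-l)\qquad(0\le l\le n)$$
with $l=m+n/2$ and $l=n/2$, and subtract.

By (5.4), at the base point,
$$D_\xi A_j\,\xi=-hb_j\big[\mathcal D(b\xi)-\xi\,\mathcal Db\big]_j-2h\sum_k(-1)^{j+k}s_1(t_j,t_k)(\xi_j-\xi_k).\tag{5.7}$$
For $\|\xi\|_{\rm Lip}\le1$, the array $s_1(t_j,t_k)(\xi_j-\xi_k)$ is bounded. Its first differences are $O(h)$ and its mixed differences are $O(h^2)$. Summation by parts in both indices shows that the last term of (5.7), summed over $j\in I$, is $O(h)$.

Let $c_l$ be the Fourier coefficients of the $2\pi$-periodic extension of
$$\Big(\frac{\sin(\vartheta/2)}{\vartheta/2}\Big)^2,\qquad|\vartheta|\le\pi .$$
This function is continuous and piecewise smooth, so $c_l=O(l^{-2})$. Also $\sum c_l=1$. Put $(\mathcal J\phi)_j=\sum_lc_l\phi_{j+l}$. Comparing eigenvalues gives $\mathcal D\mathcal J=\Delta_h$, where
$$(\Delta_h\phi)_j=h^{-2}(\phi_{j+1}-2\phi_j+\phi_{j-1}).$$

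Given $\xi\in\operatorname{Lip}(\mathbb T)$ of norm at most $1$, define the grid function $\xi^h=b^{-1}\mathcal J(b\xi)$. Then
$$\|\xi^h\|_{\rm Lip}\le C,\qquad\|\xi^h-\xi\|_\infty\le Ch\log n,\qquad\|\xi^h-\xi\|_{C^{1/2}}\le C(h\log n)^{1/2}.\tag{5.8}$$
We have $\mathcal D(b\xi^h)=\Delta_h(b\xi)$. Since $b$ is smooth, $\mathcal Db=\Delta_hb+O(h)$. Finally,
$$hb_j\big[\Delta_h(b\xi)-\xi\Delta_hb\big]_j=b_jb_{j+1}\frac{\xi_{j+1}-\xi_j}h-b_{j-1}b_j\frac{\xi_j-\xi_{j-1}}h,$$
which telescopes. Let $\mathbf 1_I^h$ be the piecewise linear interpolant of the indicator of $I$. We conclude that
$$D_\xi A(I)\,\xi^h=\big\langle-(b^2\xi')',\mathbf 1_I^h\big\rangle+O(h\log n).\tag{5.9}$$

**Step 4: uniform surjectivity.** Let $(r_0,(r_j))$ be a discrete target of norm $1$. The measure $r=\sum r_j\delta_{t_j}$ has norm at most $1$ in $\mathcal W$, and $\langle r,\mathbf 1^h_I\rangle=\sum_{j\in I}r_j$. By Proposition 7, there is a solution of
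$$\Lambda(\dot{\mathbf y},\xi)=(r_0,r)$$
whose norm is bounded independently of $h$.

Pair the second component of (4.7) with $\mathbf 1_I^h$. The pairing of $(2a\dot a/Z')'+\dot{\mathcal F}$ differs from its value on $\tilde I$ by $O(h\log n)$, by the bound for short arcs in §2.2. Combining (4.8), (5.3), (5.5), (5.8) and (5.9), we obtain at the base point
$$DE^h(\dot{\mathbf y},\xi^h)=(r_0,(r_j))+O(h^{1/2}\log n).$$
For small $h$ we can iterate on the error. So $DE^h$ is onto at the base point, with preimages bounded uniformly in $h$.

By (5.3), $D^2E^h=O(\log n)$. In view of (5.6), Lemma 4 applies on a ball of radius $h^{1/4}$ and gives a regular zero of $E^h$.

For small $h$ every $\varpi_j$ is nonzero, since $a>0$. Dividing $F_j$ by $i\varpi_j$ turns the system into (5.1), with $N=M+n$. Allowing all strengths to vary only enlarges the range of the derivative. ∎

By Lemma 3, this configuration also satisfies $\gamma_1\operatorname{Im}w_1=0$. So every vortex is stationary, and we have a solitary wave with finitely many point vortices.

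## 6. Smooth vortex cores

Let $\mathcal N$ denote convolution with $\frac1{2\pi}\log|\cdot|$. Choose a smooth radial function $\omega_0\ge0$, supported in the unit disc, with integral $2\pi$, and equal to a positive constant near $0$.

The potential $\Psi=\mathcal N\omega_0$ is radial, has $\Psi'(r)>0$ for $r>0$, and equals $\log r$ for $r\ge1$. Hence $\omega_0=\Upsilon(\Psi)$ for some $\Upsilon\in C^\infty(\mathbb R)$ that vanishes on $[0,\infty)$ and is constant near $\Psi(0)$.

Start from Proposition 8. Introduce real unknowns $\beta_j\in C^1(\overline{B_2})$ with $\beta_j(0)=0$ and $\nabla\beta_j(0)=0$. For small $\epsilon>0$ define
$$\omega^\epsilon(z_j+\epsilon X)=\frac{\gamma_j}{2\pi\epsilon^2}\,\Upsilon\big(\Psi(X)+\epsilon\beta_j(X)\big),\qquad|X|<2,$$
and $\omega^\epsilon=0$ elsewhere. For bounded $\beta_j$ and small $\epsilon$, each core is supported in $|X|\le3/2$.

Let $\psi$ be a stream function of the flow $(f,\omega^\epsilon)$, so that $\mathbf u=(-\psi_y,\psi_x)$. Put
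$$U_j(X)=\frac1\epsilon\Big[\frac{2\pi}{\gamma_j}\big(\psi(z_j+\epsilon X)-\psi(z_j)\big)-\big(\Psi(X)-\Psi(0)\big)\Big].$$
Let $\Pi$ be the operator that subtracts the first-order Taylor polynomial at $0$. We solve
$$
\mathcal B(f,\omega^\epsilon)=0,\qquad\beta_j=\Pi U_j\ \ (j\ge1),\qquad\partial_2U_1(0)=0,\qquad\nabla U_j(0)=0\ \ (j\ge2).\tag{6.1}
$$

**The limit $\epsilon\to0$.** Against smooth kernels, $\omega^\epsilon$ acts as $\sum\gamma_j\delta_{z_j}+O(\epsilon)$, and the same holds for first variations. The contribution of the $j$-th core to $\psi(z_j+\epsilon X)$ is $\frac{\gamma_j}{2\pi}\mathcal N[\Upsilon(\Psi+\epsilon\beta_j)](X)$ plus a constant. Therefore, up to an additive constant,
$$U_j\to\mathcal N[\Upsilon'(\Psi)\beta_j]-\frac{2\pi}{\gamma_j}\big(X_1\operatorname{Im}w_j+X_2\operatorname{Re}w_j\big)$$
in $C^1(\overline{B_2})$, uniformly together with first variations. Here $w_j$ refers to the point-vortex configuration.

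So the limit of (6.1) is triangular. Its diagonal blocks are (5.1), up to nonzero factors, and copies of
$$\beta\mapsto\beta-\Pi\mathcal N[\Upsilon'(\Psi)\beta].\tag{6.2}$$

**The operator (6.2) is invertible.** It is the identity minus a compact operator, so it suffices to prove injectivity. An element of its kernel extends to a smooth solution of $\Delta\beta=\Upsilon'(\Psi)\beta$ in the plane. Consider its angular Fourier modes $\beta^{(l)}(r)$.

Modes with $|l|\le1$ vanish by uniqueness for ODEs, since $\beta$ is harmonic near $0$ and $\beta(0)=0$, $\nabla\beta(0)=0$.

For $|l|\ge2$, the mode is $O(r^{|l|})$ at $0$ and $O(r^{-|l|})$ at infinity. The positive function $\Psi'$ solves the equation for $l=1$. So $\phi=\beta^{(l)}/\Psi'$ tends to zero at both ends and satisfies
$$(r\Psi'^2\phi')'=(l^2-1)\Psi'^2\phi/r .$$
The maximum principle, applied to the real and imaginary parts, gives $\phi=0$.

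The limit system thus has a regular zero with all $\beta_j=0$. By Lemma 4, (6.1) has a nearby solution for small $\epsilon$.

**The solution is a steady Euler flow.** By (6.1), $\omega^\epsilon$ is a smooth function of $\psi$ in each core with $j\ge2$. In the first core it is a smooth function of $\psi-\mu x$, for some $\mu\in\mathbb R$. By elliptic regularity, $\psi$ and $\omega^\epsilon$ are smooth.

In the cores with $j\ge2$, the product $\omega^\epsilon\psi_x$ is the $x$-derivative of a compactly supported function. In the first core, the same is true of $\omega^\epsilon(\psi_x-\mu)$. Lemma 3 gives
$$0=\operatorname{Re}\mathcal F(\Omega)=\int\omega^\epsilon\psi_x=\mu\,(\gamma_1+O(\epsilon)).$$
Hence $\mu=0$, and $\mathbf u\cdot\nabla\omega^\epsilon=0$ everywhere.

Since $\Omega$ is simply connected, there is a smooth pressure $P$ for which the Euler equations hold. Outside the cores, which is a connected set, $P+y+\frac12|\mathbf u|^2$ is constant. Normalize this constant to be $\frac12$. Then $\mathcal B=0$ gives $P=-\sigma\kappa$ on the surface, so (1.1) holds.

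## 7. End of the proofs

*Proof of Theorem A.* Sections 5 and 6 provide the point-vortex wave and the smooth wave. Their vorticity lies in $\{y<-d_*\}$. The map $f$ is holomorphic across $\mathbb R$, bi-Lipschitz on $\overline{\mathbb H}$, and as close to $f_0$ in $C^k(\mathbb R)$ as we wish. The diffeomorphism $f_0^{-1}\circ S_0$ of $\mathbb R$ has bounded derivatives. So $S=f\circ f_0^{-1}\circ S_0$ satisfies assertion 1.

It remains to prove the decay. Since $\omega$ has compact support, $R-1=O(|\zeta|^{-2})$. By Cauchy's estimates, $f'-1$ and $f''$ are $O(|\zeta|^{-5/4})$ in $D_{\alpha/2}$. The identity $R^2=J_f^2B_f$ then gives $\Im f=O(|\zeta|^{-5/4})$ in $\Sigma_{\alpha/2}$.

Now $\Im f=\Re(-i(f-\mathrm{id}))$, and this function is integrable on $\partial D_{\alpha/2}$. By Lemma 1(a) and formula (2.1), $f-\mathrm{id}=O(|\zeta|^{-1})$ in $D_{\alpha/4}$. Hence $f'-1$ and $f''$ are $O(|\zeta|^{-2})$ on $\overline{\mathbb H}$. It follows that $w-1=R/f'-1=O(|z|^{-2})$. Bernoulli's law (1.2) then gives $y=O(x^{-2})$ on the surface. ∎

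*Proof of Corollary B.* The stated set is closed, and it contains every profile by (1.2).

Conversely, let $\eta$ belong to it. Choose $\chi\in C_c^\infty(\mathbb R)$ equal to $1$ near the compact set where $g\eta-\sigma\kappa(\eta)\ge c^2/4$. For small $\delta>0$, the function $\eta-\delta\chi$ satisfies the strict inequality, uniformly in $x$. Truncating and mollifying it gives $\eta_0\in C_c^\infty(\mathbb R)$ that is close to $\eta$ in $C^k$ and still satisfies the strict inequality.

Apply Theorem A, with $k+1$ in place of $k$, to $S_0(x)=x+i\eta_0(x)$. For small $\varepsilon$ the resulting surface is a graph whose profile is close to $\eta_0$ in $C^k$. This profile lies in $C_0^k$, because $f-\mathrm{id}$ and all its derivatives tend to zero along $\mathbb R$. ∎
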